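\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Or}{{\mathcal O}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\disc}{{\rm disc}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Arithmetic groups of type $A_{2m}$]{Arithmetic groups of type $A_{2m}$:
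from the congruence subgroup problem to units of integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Serre's congruence subgroup conjecture for the norm one group of every
central division algebra of odd degree over a number field. The proof also
applies to the outer forms of type $A_{2m}$ that split at one of the chosen
places, given the Margulis--Platonov property, and hence to all lattices in
$\SL_n$, $n\ge 3$ odd, over a local field of characteristic zero. As an
application, we compute the congruence kernel of the unit group of $\Z G$ for
every finite group $G$ of odd order. We show that a non-central congruence
kernel would force the units in a positive proportion of a family of number
fields to be squares modulo many primes, and we exclude this by counting pairs
of quadratic forms.
\end{abstract}

\maketitle

\section{Introduction}

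Much of what is known about the unit group $\U(\Z G)$ of the integral group
ring of a finite group $G$ comes from the solution of the congruence subgroup
problem in the simple components of $\Q G$. The work of Bass, Milnor and Serre
\cite{BMS} and its extensions underlie the generators of a subgroup of finite
index found by Ritter and Sehgal \cite{RS} and by Jespers and Leal \cite{JL}.
They also underlie the three nilpotent groups of Jespers, Olteanu and del
R\'io \cite{JOR}. These results assume that $\Q G$ has no exceptional
components. The hardest exceptional components are the non-commutative division
algebras, since they contain no elementary matrices. They already occur for a
group of order $63$. Caicedo and del R\'io \cite{CR} identified them as the
obstacle to deciding when the congruence kernel of $\U(\Z G)$ is finite, and
the later descriptions of this kernel in \cite{CRZ,CJT} exclude them.

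This obstacle is the main open case of a conjecture of Serre \cite{Ser}. Let
$\G$ be an absolutely almost simple simply connected group over a number field
and let $S$ be a finite set of places. The conjecture predicts that the
$S$-congruence kernel is finite if the $S$-rank is at least two and $\G$ is
isotropic at the finite places of $S$. It is known for isotropic groups
\cite{Rag} and for many anisotropic ones; see the survey \cite{PR1}. For
$\G=\SL_1(D)$, with $D$ a division algebra, the available results require $S$
to be infinite. Prasad and Rapinchuk \cite{PR2} treated sets containing a
generalized arithmetic progression, and Rapinchuk \cite{Rap} recently treated
sets of positive density. The case of finite $S$ is listed as open in
\cite{CJT,Rap}.

In this paper we prove the conjecture for $\SL_1(D)$ whenever $D$ has odd
degree, over every number field and for every admissible $S$. The main result
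(Theorem~\ref{main}) covers every form of $\SL_n$, $n\ge3$ odd, that splits at
some place of $S$. For the outer forms we assume the Margulis--Platonov
property, a proof of which over all number fields has recently appeared in the
preprint \cite{OAI}. Groups of type $A_{n-1}$ with $n$ even are not treated.

Section~2 collects the results we quote and proves a counting lemma. In
Section~3 we suppose that the congruence kernel is not central. We show that,
in the profinite completion of an arithmetic subgroup, the centralizer of a
random element $t$ is then essentially generated by $t$ modulo suitable primes.
The use of centralizers of regular elements goes back to \cite{PR2}. In
Section~4 we show that the elements with this property account for a positive
proportion of all characteristic polynomials. Since the rank is at least two,
the field generated by $t$ contains a unit independent of $t$, and this unit is
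forced to be a square modulo many primes.

In Section~5 we prove that such polynomials are rare. Here we use the
correspondence between square classes and pairs of quadratic forms, and the
separation of a fundamental domain into a main body and a cusp, as in the work
of Wood \cite{Woo}, Bhargava and Gross \cite{BG}, Bhargava, Shankar and Wang
\cite{BSW} and Siad \cite{Sia}. The closest result is due to Shankar, Siad and
Swaminathan \cite{SSS}, who combined this method with counting on symmetric
varieties to study cubic fields generated by a unit. We need only an upper
bound, but in every odd degree and over every base field.

In Section~6 we prove the main theorem and give the applications. In
particular, for $G$ of odd order, the congruence kernel of $\U(\Z G)$ is the
product of the groups of roots of unity in the centres of the non-commutative
simple components of $\Q G$.

\section{Preliminaries}

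Throughout, $K$ is a number field, $n=2m+1\ge 3$, $d=n(n-1)/2$, and $\G$ is an
absolutely almost simple simply connected $K$-group of type $A_{n-1}$. In the
\emph{inner case}, $k=K$ and $\G=\SL_1(D)$. In the \emph{outer case}, $k/K$ is
a quadratic extension with conjugation $c\mapsto\bar c$, and $\G=\SU(D)$ for an
involution of $D$ extending this conjugation. In both cases $D$ is a central
simple $k$-algebra of degree $n$. The characteristic polynomial of an element
of $\G(K)$ means its reduced characteristic polynomial over $k$.

We fix a finite set $S$ of places of $K$, containing the archimedean ones, such
that
\begin{enumerate}
\item[(H)] $\G$ is isotropic at the finite places of $S$, and $\G\cong\SL_n$
over $K_{v_0}$ for some $v_0\in S$.
\end{enumerate}
Let $w_0$ be a place of $k$ over $v_0$ giving this isomorphism. In the outer
case there is a second place $\bar w_0$ over $v_0$. A set of places of $K$ also
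denotes the set of places of $k$ over it, and $\Or$ is the ring of $S$-integers
of $k$. Absolute values are normalized so that the product formula holds. For a
prime $\pp$ we write $\Or_\pp$ for the completed valuation ring, $\F_\pp$ for
the residue field and $q_\pp=|\F_\pp|$. Put $\G_S=\prod_{v\in S}\G(K_v)$.

Let $\wh\G$ be the completion of $\G(K)$ in the topology defined by the
$S$-arithmetic subgroups, and let $\A_S$ be the ring of adeles of $K$ away from
$S$. By strong approximation there is an exact sequence
$$1\longrightarrow C\longrightarrow\wh\G\stackrel{\pi}{\longrightarrow}\G(\A_S)
\longrightarrow 1,$$
where the profinite group $C$ is the \emph{$S$-congruence kernel}. The map
$\pi$ is open and proper.

The \emph{Margulis--Platonov property} (MP) says that every non-central normal
subgroup of $\G(K)$ is the inverse image of an open normal subgroup of
$\prod\G(K_v)$, where $v$ runs through the finite places at which $\G$ is
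anisotropic. It is a theorem in the inner case \cite[\S3.5]{PR1}. We assume it
in the outer case. We write $\mu(K)$ for the group of roots of unity of $K$.

\begin{theorem}\label{known}
{\rm \cite[\S3.4, Theorems 2 and 3]{PR1}, \cite[Theorem B]{PR2}}
\begin{enumerate}
\item The closure $C_1$ of $[C,\wh\G]$ has finite index in $C$.
\item If $C$ is central, then it is isomorphic to a subgroup of $\mu(K)$. It is
trivial if $S$ contains a finite place or a real place at which $\G$ splits,
and it is isomorphic to $\mu(K)$ if all places of $S$ are complex.
\item Let $k'/K$ be a finite Galois extension containing $k$. Suppose that
$S'\supseteq S$ contains almost all primes that split completely in $k'$, and
no finite place at which $\G$ is anisotropic. Then the $S'$-congruence kernel
is trivial.
\end{enumerate}
\end{theorem}

Next, let $\Delta$ be an $S$-arithmetic subgroup of $\mathcal G=\G_S$ or of
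$\mathcal G=\prod_{w\in S}\SL_n(k_w)$. By (H) and strong approximation, the
only vectors of $L^2(\Delta\backslash\mathcal G)$ fixed by the factor
$\SL_n(k_{w_0})$ are the constants. Since $n\ge3$, the uniform decay of matrix
coefficients gives the following.

\begin{theorem}\label{decay}{\rm\cite{Oh}}
There is $\kappa>0$ such that, for $a\in\SL_n(k_{w_0})$ and smooth compactly
supported functions $f_1,f_2$ on $\Delta\backslash\mathcal G$,
$$\int f_1(g)f_2(ga)\,dg=\frac{\int f_1\int f_2}{\vol(\Delta\backslash\mathcal G)}
+O\big(\|a\|^{-\kappa}\mathcal S(f_1)\mathcal S(f_2)\big),$$
uniformly in $\Delta$. Here $\mathcal S$ is a fixed $L^2$-Sobolev norm, and at
the finite places the $f_i$ are invariant under a fixed open subgroup.
\end{theorem}

Fix gauge forms on $\G$ and on the affine space of characteristic polynomials.
Their quotient is an invariant volume form $\omega_P$ on the fibre
$Z_P\subseteq\G$ over a separable polynomial $P$. The characteristic polynomial
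map is flat and its fibres have rational singularities \cite{Slo}. Hence
\cite[Theorem A]{CGH}, applied to its Weil restriction to $\Q$, gives the next
bound.

\begin{theorem}\label{density}
The integrals $\sigma_\pp(P)=\int_{Z_P(\Or_\pp)}|\omega_P|$ are bounded,
uniformly in $P$ and in the primes $\pp$ outside a finite set.
\end{theorem}

For $b\in k_S=\prod_{w\in S}k_w$ put $\|b\|=\prod_{w\in S}|b|_w$. We write
$f\prec b$ if $|f|_w\ll|b|_w$ for all $w\in S$. A non-zero ideal $\mathfrak g$
of $\Or$ has $O(\|b\|/[\Or:\mathfrak g])$ non-zero elements $f\prec b$.

\begin{lemma}\label{det}
Let $a_1,\dots,a_r,b_1,\dots,b_r,c\in k_S^\times$ have all their absolute
values between $X^{-O(1)}$ and $X^{O(1)}$. The number of $\gamma\in M_r(\Or)$
with $\gamma_{ij}\prec a_ib_j$ and $0\ne\det\gamma\prec c$ is
$$\ll(\log X)^{O(1)}\,\|c\|\,
\frac{\prod_{i,j}\max(1,\|a_ib_j\|)}{\prod_i\|a_ib_i\|}.$$
\end{lemma}

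\begin{proof}
We use induction on $r$, the case $r=1$ being clear. Assume that $\|b_r\|$ is
the largest of the $\|b_j\|$. Fix the first $r-1$ columns. Let $\mathfrak g$ be
the ideal generated by their maximal minors, and choose $i$ such that the minor
$M$ omitting row $i$ is non-zero.

The determinant is a linear form in the last column, with values in
$\mathfrak g$. Omitting coordinate $i$ maps its kernel in $\Or^r$
isomorphically onto a sublattice of $\Or^{r-1}$ of index
$\|M\|/[\Or:\mathfrak g]$. By Minkowski's theorem, each of the first $r-1$
columns has a non-zero $\Or$-multiple whose entries are $\prec a_hb_r$. So this
sublattice has a fundamental domain inside a bounded dilate of the box in which
we are counting. Each value of the determinant is therefore taken
$\ll[\Or:\mathfrak g]\,\|M\|^{-1}\prod_{h\ne i}\|a_hb_r\|$ times. Hence the
number of last columns is
$$\ll\frac{\|c\|}{\|M\|\,\|a_ib_r\|}\prod_h\max(1,\|a_hb_r\|).$$
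There are $\ll\prod_{j<r}\max(1,\|a_ib_j\|)$ choices for the rest of row $i$.
Finally, split the values of $M$ into $(\log X)^{O(1)}$ dyadic boxes, and sum
$\|M\|^{-1}$ over each box by the induction hypothesis.
\end{proof}

\section{Centralizers in the profinite completion}

Until the proof of Theorem~\ref{main} we suppose that $C$ is not central, that
is, $C_1\ne1$. Put $e_0=[C:C_1]$. The group $\wt\G=\wh\G/C_1$ is a finite
central extension of $\G(\A_S)$. It acts, with open stabilizers, on the set of
open normal subgroups of $C_1$.

Let $\pp\notin S$ be a prime at which $\G$ splits. Denote by $E_\pp$ the
closure of the commutator subgroup of the inverse image of $\G(K_\pp)$ in
$\wt\G$. It is a perfect central extension of $\SL_n(K_\pp)$. It is normal in
$\wt\G$ and centralizes the elements with trivial $\pp$-component. As in
$\SL_n(K_\pp)$, every proper open subgroup of $E_\pp$ is compact.

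\begin{lemma}\label{moves}
Let $N$ be a proper open normal subgroup of $C_1$, and let $k'/K$ be a finite
Galois extension containing $k$. There are infinitely many primes $\pp$ that
split completely in $k'$ and for which $E_\pp$ does not fix $N$.
\end{lemma}

\begin{proof}
Suppose that $E_\pp$ fixes $N$ for all $\pp\in\mathcal P$, where $\mathcal P$
consists of almost all primes that split completely in $k'$. Then $E_\pp$ fixes
all $\wh\G$-conjugates of $N$. Let $N_0$ be their intersection. We work in
$\wh\G/N_0$.

Let $Z_\pp$ be the centralizer of $C_1/N_0$ in the inverse image of $E_\pp$.
The centralizer of each finite quotient of $C_1/N_0$ has finite index, so it
maps onto $E_\pp$. By compactness $Z_\pp$ maps onto $E_\pp$. If $y$ has trivial
$\pp$-component, then $z\mapsto[y,z]$ is a homomorphism from $Z_\pp$ to the
abelian group $Z_\pp\cap C_1/N_0$. So $y$ centralizes $[Z_\pp,Z_\pp]$.

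Let $Z$ be the closed normal subgroup generated by the $[Z_\pp,Z_\pp]$ with
$\pp\in\mathcal P$. It maps onto the restricted product of the $\G(K_\pp)$,
$\pp\in\mathcal P$, and it centralizes the inverse image of the complementary
factor. Hence $Z\cap C/N_0$ is central. The quotient by $Z$ is an extension of
$\G(\A_{S\cup\mathcal P})$ by a profinite group, in which $\G(K)$ is dense. By
Theorem~\ref{known}(3) this profinite group is trivial. Thus $C/N_0$ is
central, and $C_1\subseteq N_0$, a contradiction.
\end{proof}

Fix a maximal open normal subgroup $N$ of $C_1$, and put $F=C_1/N$. Choose a
small compact open subgroup $\Theta$ of $\wh\G$ that normalizes $N$, acts
trivially on $F$ and satisfies $\Theta\cap C\subseteq N$. Put
$\wh\Gamma=\Theta C_1$. Then $\wh\Gamma\cap C=C_1$, and $C_1\to F$ extends to a
homomorphism $\rho:\wh\Gamma\to F$. We may assume that $U=\pi(\wh\Gamma)$ is a
product $\prod_{\pp\notin S}U_\pp$. The group $\wh\Gamma$ is the profinite
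completion of the $S$-arithmetic group $\Gamma=\G(K)\cap\wh\Gamma$.

Let $T_0$ be a finite set of primes, disjoint from $S$, such that at every
$\pp\notin S\cup T_0$ the group $\G$ has good reduction, $U_\pp=\G(\Or_\pp)$,
and $\pp\nmid 2e_0|F|$. We call $\pp\notin S\cup T_0$ \emph{split} if it splits
completely in $k$. In that case we choose a prime of $k$ over $\pp$ and use it
to identify $U_\pp$ with $\SL_n(\Or_\pp)$. We say that $g\in\wh\Gamma$ is
\emph{regular at $\pp$} if its reduction has $n$ distinct eigenvalues in
$\F_\pp$.

Since $\SL_n(\Or_\pp)$ is a maximal subgroup of $\SL_n(K_\pp)$, the following
holds for split $\pp$.
\begin{enumerate}
\item[$(*)$] A subgroup of $\wt\G$ that contains $\wh\Gamma/C_1$ and an element
with $\pp$-component outside $U_\pp$ contains $E_\pp$.
\end{enumerate}
Indeed, its image in $\G(\A_S)$ projects onto $\G(K_\pp)$. So this image meets
$\G(K_\pp)$ in an open normal subgroup, and hence contains it. The subgroup
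then meets $E_\pp$ in an open subgroup of finite index, which is $E_\pp$.

Using Lemma~\ref{moves}, fix a split prime $v$ such that $E_v$ does not fix
$N$. For a split prime $\pp\ne v$, let $\mathcal N_\pp$ be the set of those
$g\in\wh\Gamma$ that are regular at $v$ and at $\pp$ and commute with some
$z\in\wh\Gamma$ such that $z^n$ is not a power of $g$ modulo $\pp$. By
compactness $\mathcal N_\pp$ is closed.

\begin{proposition}\label{null}
For every positive integer $e$ there are infinitely many primes $\pp$, split
completely in $k(\zeta_{2e})$, such that $\mathcal N_\pp$ has Haar measure
zero.
\end{proposition}

\begin{proof}
We first choose $\pp$, split completely in $k(\zeta_{2e})$, by
Lemma~\ref{moves}. If $F$ is non-abelian, we require that $E_\pp$ does not fix
$N$. If $F=\Z/p\Z$, let $M$ be the $\wt\G$-module of continuous homomorphisms
$C_1\to F$, and put $\varphi=\rho|_{C_1}$. Choose $x\in E_v$ with
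$\psi=x\varphi-\varphi\ne0$, and require that $E_\pp$ does not fix $\psi$. As
$E_\pp$ and $E_v$ commute, $E_\pp$ then does not fix the image of $\varphi$ in
$M/M^{E_v}$.

Let $g_0\in\wh\Gamma$ be regular at $v$ and $\pp$. By Fubini's theorem it is
enough to show that $cg_0\notin\mathcal N_\pp$ for almost all $c\in C_1$. After
a conjugation, the $\pp$-component of $g_0$ is diagonal. Take an element of the
centralizer of its $v$-component that generates an unbounded subgroup, and let
$s\in E_v$ be the $e_0$-th power of a lift.

Let $\varpi$ be a uniformizer at $\pp$. The matrices
$\left(\begin{smallmatrix}1&\varpi^{-1}y\\0&1\end{smallmatrix}\right)$, with
$y\in\Or_\pp^{n-1}$, form a group of pro-order prime to $e_0$. This group
therefore lifts uniquely to $\wt\G$. For $j\in\Z$ and $y\in Y=\F_\pp^{n-1}$,
let $u_y$ be the lift of a matrix representing $y$, and choose
$h_{j,y}\in\wh\G$ over $s^ju_y$.

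Suppose that $z\in\wh\Gamma$ and that $\pi(z)$ commutes with $\pi(g_0)$. Then
$z$ commutes with $s$ in $\wt\G$, its $\pp$-component is diagonal, and
$$zh_{j,y}\wh\Gamma=h_{j,zy}\wh\Gamma,$$
where diagonal matrices act on $Y$ by conjugation. Let $y=(1,\dots,1)$, and let
$O$ be its orbit under $\langle g_0\rangle$, of length $r$. Only scalar
diagonal matrices fix $y$. So if $z^n$ is not a power of $g_0$ modulo $\pp$,
then $y'=zy$ lies in a different orbit $O'$ of length $r$. Put
$$\beta_{j,y}(c)=\rho\big(h_{j,y}^{-1}(cg_0)^rh_{j,y}\big),$$
and define $\beta_{j,y'}$ in the same way. If $z$ commutes with $cg_0$, then
\begin{equation}\label{sym}
\beta_{j,y}(c)\text{ and }\beta_{j,y'}(c)\text{ are conjugate in $F$ for all }
j\in\Z.
\end{equation}
There are finitely many possible $y'$, so it suffices to show that (\ref{sym})
defines a null set for each of them. Expanding $(cg_0)^r$, we see that
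$\beta_{j,y}(c)$ is the product of a constant and of fixed conjugates of the
elements $\rho(h_{j,y''}^{-1}ch_{j,y''})$, one for each $y''\in O$.

Assume that $F$ is non-abelian. By $(*)$, the subgroups
$h_{j,y''}Nh_{j,y''}^{-1}$, for $j\in\Z$ and $y''\in Y$, are distinct. So $C_1$
maps onto the product of the corresponding simple quotients. Hence all the
$\beta_{j,y}$ and $\beta_{j,y'}$ are independent and uniformly distributed, and
(\ref{sym}) has probability zero.

Assume that $F=\Z/p\Z$. Then $\beta_{j,y}-\beta_{j,y'}$ is a constant plus
$s^j\chi$, where
$$\chi=\sum_{y''\in O}u_{y''}\varphi-\sum_{y''\in O'}u_{y''}\varphi.$$
If the $s^j\chi$ span an infinite-dimensional space, then (\ref{sym}) has
probability zero. Otherwise a positive power of $s$ fixes $\chi$, and so
$\chi\in M^{E_v}$. Consider the linear map
$$\overline{\F}_p[Y]\longrightarrow(M/M^{E_v})\otimes\overline{\F}_p,\qquad
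y''\mapsto u_{y''}\varphi.$$
Its kernel is stable under $Y\rtimes\GL_{n-1}(\F_\pp)$ and contains the
non-constant function $1_O-1_{O'}$. As $p\nmid|Y|$, the kernel contains a
non-trivial character of $Y$, and hence all of them. Thus it contains all
functions of sum zero, and every $u_{y''}$ fixes $\varphi$ modulo $M^{E_v}$. By
$(*)$ so does $E_\pp$, contrary to the choice of $\pp$.
\end{proof}

\section{Characteristic polynomials}

We now fix a finite set of primes $T\supseteq T_0\cup\{v\}$, disjoint from $S$.
We include in $T$ a second split prime $v'$, the exceptions in
Theorem~\ref{density}, and all primes outside $S$ of norm below a bound
depending only on $\G$. For $\pp\in T$ choose a non-empty compact open set
$W_\pp\subseteq U_\pp$ of regular semisimple elements whose centralizers are
conjugate under $U_\pp$. We require the elements of $W_v$ to be regular at $v$,
and those of $W_{v'}$ to have irreducible characteristic polynomial. Let
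$W\subseteq\wh\Gamma$ be the open and closed set defined by these conditions.

Let $\xi\in K_{v_0}$ tend to infinity, and put
$$X=|\xi|^2,\qquad\alpha=\diag(\xi,\dots,\xi,\xi^{1-n})\in\SL_n(k_{w_0}).$$
We consider monic polynomials $P\in\Or[Z]$ of degree $n$ with the following
properties. The constant $\delta>0$ and the implied constants are fixed in
Proposition~\ref{many}.
\begin{enumerate}
\item[(P1)] $P$ is irreducible over $k$ and $P(0)=-1$. In the outer case
$\bar P(Z)=-Z^nP(1/Z)$.
\item[(P2)] $P$ has roots $t_1,\dots,t_n$ in $k_{w_0}$, with
$|t_i|\asymp|t_i-t_j|\asymp X$ for $i<n$ and $j\ne i$. At the places of
$S\cup T$ not over $v_0$, the roots and their differences have absolute value
$\asymp1$.
\item[(P3)] If $\pp\notin S\cup T$ and $q_\pp\le X^\delta$, then
$\pp^2\nmid\disc P$.
\end{enumerate}
Note that $\disc P\in K$, and that $|t_n|\asymp X^{1-n}$ at $w_0$.

\begin{proposition}\label{many}
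There are $\delta,c_1>0$ with the following property. For every closed null set
$\mathcal N\subseteq\wh\Gamma$ and all sufficiently large $X$, at least
$c_1X^d$ polynomials satisfying {\rm(P1)--(P3)} are characteristic polynomials
of elements of $(\Gamma\cap W)\setminus\mathcal N$.
\end{proposition}

\begin{proof}
Fix $b\in\G_S$, regular semisimple at every place and diagonal at $v_0$, and
put $a=\alpha^2b$. Let $\phi\ge0$ be a smooth function supported in a small
symmetric neighbourhood $\mathcal V$ of $1$ in $\G_S$, with
$(\int\phi)^2=\vol(\Gamma\backslash\G_S)$. Define a measure on $\Gamma$ by
$$\nu(t)=\int\phi(g)\phi(t^{-1}ga)\,dg.$$
It is supported in $\mathcal Va\mathcal V$, and
$\nu(t)\ll\vol(\mathcal V^2\cap a\mathcal V^2a^{-1})\ll X^{-2d}$. By
Theorem~\ref{decay}, after decreasing $\kappa$,
\begin{equation}\label{equi}
\nu(\gamma\Gamma')=[\Gamma:\Gamma']^{-1}+O(X^{-\kappa})
\end{equation}
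uniformly for all cosets of subgroups $\Gamma'$ of finite index. In particular
$\nu(\mathcal N)\to0$, because $\mathcal N$ lies in open and closed sets of
arbitrarily small measure.

If $t\in\mathcal Va\mathcal V$, then at $v_0$ the matrix $\xi^{-2}t$ is close
to $b\,\diag(1,\dots,1,0)$. So its eigenvalues are separated and its eigenlines
are close to the coordinate axes. Consequently the characteristic polynomial
$P$ of $t\in\Gamma\cap W\cap\mathcal Va\mathcal V$ satisfies (P1) and (P2). We
bound the mass $\nu(P)$ of the fibre $Z_P$, assuming also (P3).

Let $J$ be the centralizer of $t$, an anisotropic torus, and let $L(s,J)$ be
the Artin $L$-function of its character group. Let $f$ be the characteristic
function of $\mathcal V^2a\mathcal V^2\times U$ in the adelic group $\G(\A)$.
Then
$$\nu(P)\ll X^{-2d}\int_{\G(K)\backslash\G(\A)}\sum_{t'\in Z_P(K)}
f(g^{-1}t'g)\,dg.$$
We unfold the integral with Tamagawa measures, as in \cite{FLN}. The number of
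rational conjugacy classes in an adelic one is at most the order of the
Tate--Shafarevich group of $J$. By Ono's formula \cite{Ono}, this order times
the Tamagawa number of $J$ is bounded in terms of $n$. The quotient of the
gauge forms of $\G$ and $J$ is a $K^\times$-multiple of $\omega_P$. Hence
\begin{equation}\label{orb}
\nu(P)\ll X^{-2d}L(1,J)\prod_{w\mid\infty}\int_{Z_P(K_w)}f_w|\omega_P|\;
\prod_{\pp}\Big(L_\pp(1,J)^{-1}\int_{Z_P(K_\pp)}f_\pp|\omega_P|\Big).
\end{equation}

At $v_0$, the Weyl integration formula shows that $\omega_P$ is a constant
multiple of $\prod_{i<j}(t_i-t_j)$ times a fixed form on the quotient of
$\SL_n$ by the diagonal torus. By the position of the eigenlines, the integral
is $\ll X^d$. At the other places of $S\cup T$ the polynomial $P$ stays in a
compact set of separable polynomials, so the factors are bounded.

Now let $\pp\notin S\cup T$. If $\pp\nmid\disc P$, the factor is
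$|\G(\F_\pp)|q_\pp^{-\dim\G}=1+O(q_\pp^{-2})$. If $\pp\mid\disc P$ and
$q_\pp\le X^\delta$, then the order defined by $P$ is maximal at $\pp$. So all
points of $Z_P(\Or_\pp)$ reduce to cyclic matrices, which are smooth points of
the geometrically irreducible special fibre. By the Lang--Weil estimate the
factor is at most $1+O(q_\pp^{-1/2})$. Only $O(1)$ prime divisors of $\disc P$
remain, and their factors are bounded by Theorem~\ref{density}.

Put $E=k(t)$. In the inner case $L(s,J)=\zeta_E(s)/\zeta_K(s)$. In the outer
case $L(s,J)$ is the $L$-function of the quadratic extension $E/E^+$, where
$E^+$ is the fixed field of the involution, divided by that of $k/K$. The
completed numerator, with its poles removed, is increasing for real $s\ge1$ by
its Hadamard product. Its conductor is $X^{O(1)}$. Therefore
$$L(1,J)\ll L(1+1/\log X,J)\ll\exp\Big(\sum_{q_\pp\le X^\delta}a_\pp/q_\pp\Big),$$
where $a_\pp$ is the trace of Frobenius. For $\pp\notin S\cup T$ put
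$\ell_\pp(t)=a_\pp/q_\pp$ if $\pp\nmid\disc P$, and
$\ell_\pp(t)=cq_\pp^{-1/2}$ otherwise, where $c$ is a large constant. With
$\ell=\sum_{q_\pp\le X^\delta}\ell_\pp$, we obtain from (\ref{orb}) that
\begin{equation}\label{mass}
\nu(P)\ll X^{-d}\exp\ell(t).
\end{equation}

The function $\ell_\pp$ depends only on $t$ modulo $\pp$. On $\G(\F_\pp)$ the
Frobenius is equidistributed in a coset of the Weyl group, up to
$O(q_\pp^{-1})$, and its trace has average zero on this coset. So $\ell_\pp$
has mean $O(q_\pp^{-3/2})$ and mean square $O(q_\pp^{-2})$. The discriminant is
a square-free function on $\G$, so it is divisible by $\pp^2$ on a proportion
$O(q_\pp^{-2})$ of $U_\pp$. As $T$ contains the small primes, the sum of these
proportions is at most $1/2$.

Take $\delta$ small. Then (\ref{equi}) allows us to treat conditions at any two
primes of norm at most $X^\delta$, and the condition $W$, as independent, with
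total error $o(1)$. Hence the elements of $W$ satisfying (P3) have mass at
least $\vol(W)/2-o(1)$, and $\sum_t\nu(t)\ell(t)^2=O(1)$. By Chebyshev's
inequality, the elements of $W\setminus\mathcal N$ that satisfy (P3) and have
$\ell(t)$ below a suitable constant have mass at least $\vol(W)/4$ for large
$X$. This constant does not depend on $\mathcal N$. The proposition now follows
from (\ref{mass}).
\end{proof}

\section{Units and pairs of quadratic forms}

Let $P$ satisfy (P1)--(P3), and write $E=k[Z]/(P)=k(t)$. In the outer case we
extend the conjugation to $E$ by $\bar t=t^{-1}$. Let $R$ be the ring of those
$S$-integers of $E$ that lie in $\Or_w[t]$ for all $w\notin S\cup T$. Let
$R^1$ be the group of units $\varepsilon$ of $R$ with $N_{E/k}(\varepsilon)=1$
and, in the outer case, $\varepsilon\bar\varepsilon=1$.

Fix a positive integer $e$, and let $\Sigma$ be a finite set of primes outside
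$S\cup T$ that split completely in $k(\zeta_{2e})$. We say that $P$ is
\emph{$\Sigma$-special} if there is $\varepsilon\in R^1$ such that
\begin{enumerate}
\item[(S1)] neither $\varepsilon$ nor $\varepsilon t$ is a square in
$R^\times$;
\item[(S2)] whenever $\pp\in\Sigma$ and $P$ has $n$ distinct roots $t_i$ in
$\F_\pp$, all of them $2e$-th powers, the values $\varepsilon(t_i)$ are squares
in $\F_\pp$.
\end{enumerate}

\begin{proposition}\label{few}
There are $c_2>0$, $\theta<1$ and a finite set $T'\supseteq T$ such that, for
every $\Sigma$ disjoint from $T'$, the number of $\Sigma$-special polynomials
is at most $(c_2\theta^{|\Sigma|}+o(1))X^d$ as $X\to\infty$.
\end{proposition}

The proof occupies the rest of this section. We first attach matrices to a
special polynomial.

Let $\tau(f)=\sum_if(t_i)/P'(t_i)$. This is the coefficient of $t^{n-1}$ when
$f\in E$ is written in the basis $1,t,\dots,t^{n-1}$. Consider the symmetric
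bilinear forms
$$A(f,f')=\tau(\varepsilon t^{-1}ff'),\qquad B(f,f')=\tau(\varepsilon ff').$$
For $w\notin S\cup T$ both are unimodular on $\Or_w[t]$, and we let
$\|\cdot\|_{A,w}=\|\cdot\|_{B,w}$ be the norm defined by this lattice. For
$w\in S\cup T$ put
$$\|f\|_{A,w}=\max_i\Big|\frac{\varepsilon(t_i)f(t_i)^2}{t_iP'(t_i)}\Big|_w^{1/2},
\qquad
\|f\|_{B,w}=\max_i\Big|\frac{\varepsilon(t_i)f(t_i)^2}{P'(t_i)}\Big|_w^{1/2}.$$
In a basis adapted to its own norm, each form has a bounded matrix with bounded
inverse, whatever the size of $\varepsilon$. The two norms are uniformly
equivalent at the places not over $v_0$. At $w_0$ they are both diagonal in the
eigenbasis of $t$, and they differ by $\alpha$, up to bounded factors.

In the outer case, comparison on $1,t^{-1},\dots,t^{1-n}$ gives
$\overline{\tau(\bar f)}=\tau(t^{n-2}f)$. Hence the semilinear involution
$\sigma(f)=\varepsilon^{-1}t^m\bar f$ satisfies
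$$\overline{B(\sigma f,\sigma f')}=A(f,f'),\qquad
\|\sigma f\|_{B,\bar w}=\|f\|_{A,w}.$$
Let $V$ be the $K$-space fixed by $\sigma$, so that $E=V\otimes_Kk$. At each
place of $K$ we give $V$ the restriction of a $B$-norm over it, choosing
$\bar w_0$ over $v_0$. The induced norm on $V\otimes_Kk$ is $\|\cdot\|_A$ at
$w_0$, and is uniformly equivalent to $\|\cdot\|_B$ at all other places.

We use reduction theory \cite[Chapter 5]{PlR} in the following form. Let $H$ be
$\SL_n$, or the special orthogonal group of a form written in a Witt basis,
over a number field. Fix a place of this field. Every adelic point of $H$ is
the product of a rational point, an element
$\lambda=\diag(\lambda_1,\dots,\lambda_n)$ with
$|\lambda_1|\ge\dots\ge|\lambda_n|$, and an element of a fixed compact set.
Here $\lambda$ belongs to a fixed lattice in the diagonal split torus at the
chosen place. Let $\Delta_H$ be the modulus character of the standard minimal
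parabolic subgroup. Then $\sum_\lambda\Delta_H(\lambda)^{-1}<\infty$. Moreover,
there are $\gg\Delta_H(\lambda)$ rational points $h$ of its unipotent radical
for which $\lambda^{-1}h\lambda$ lies in a fixed compact set.

The forms $A$ and $B$ are unimodular outside $S\cup T$. By the
Hasse--Minkowski theorem they are isometric to forms $A_0$ and $B_0$ from a
finite list, and we may fix $A_0$ and $B_0$. Put $H_2=\SO(B_0)$ over $k$.
Reduction at $w_0$ gives a $k$-basis $f_1,\dots,f_n$ of $E$ in which $B$ is
$B_0$ and the $B$-norms are, up to a fixed compact set, the standard norms
composed with some $\lambda^{(2)\,-1}$.

We choose another basis $e_1,\dots,e_n$ and an element $\lambda^{(1)}$ in the
same way. In the inner case we use $H_1=\SO(A_0)$ and the $A$-norms. In the
outer case we use $H_1=\SL_n$ over $K$ and the normed space $V$, whose
determinant has height $\asymp1$. Write $e_j=\sum_i\gamma_{ij}f_i$. The
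comparison of the norms gives
\begin{equation}\label{ball}
\lambda^{(2)\,-1}\gamma\lambda^{(1)}\in\Omega\alpha\Omega,
\end{equation}
where $\Omega$ is a fixed compact subset of the adelic group $\GL_n(\A_k)$. We
choose $T'$ so that $A_0$ and $B_0$ are unimodular outside $S\cup T'$, and so
that $\Omega$ has component $\GL_n(\Or_w)$ there. By (\ref{ball}), $\gamma$ has
bounded denominators and $\det\gamma$ lies in a fixed finite set.

In the basis $(e_j)$ the matrix of $B$ is $\gamma^{\rm t}B_0\gamma$. The matrix
of $A$ is $A_0$ in the inner case, and the conjugate of the matrix of $B$ in
the outer case. As $t=A^{-1}B$, the matrix $\gamma$ determines $P$.

We may replace $\gamma$ by $h_2\gamma h_1$, with $h_i\in H_i$ one of the
unipotent elements above, at the cost of enlarging $\Omega$. These matrices are
distinct. Indeed, if $h_2\gamma h_1=\gamma$, then $h_1$ preserves $A$ and $B$,
so it is a unipotent element of the field $E$, and $h_1=1$. Thus
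\begin{equation}\label{mult}
\text{each special $P$ gives }\gg\Delta_{H_1}(\lambda^{(1)})\Delta_{H_2}(\lambda^{(2)})
\text{ matrices satisfying (\ref{ball}).}
\end{equation}

Define the \emph{shape} $(x,y)$ of $P$ by
$$\|\lambda^{(1)}_j\|=X^{x_j+1/2},\qquad\|\lambda^{(2)}_i\|=X^{y_i},$$
where both norms are taken in $k_S$. The sequences $x$ and $y$ are
non-increasing, $y_i+y_{n+1-i}=0$ and $\sum x_j=-n/2$. In the inner case also
$x_j+x_{n+1-j}=-1$. The entry $\gamma_{ij}$ lies in a box of volume
$\asymp X^{y_i-x_j}$, so it vanishes if $x_j-y_i$ exceeds a fixed multiple of
$1/\log X$.

\begin{lemma}\label{shape}
Up to errors $O(1/\log X)$, the shape satisfies
\begin{enumerate}
\item[(a)] $x_j\le y_j$ for all $j$;
\item[(b)] for each $j<n$, either $x_j\le y_{j+1}$ or $x_{n-j}\le y_{n-j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, then $\gamma$ is singular. Suppose that (b) fails for $j$. Then
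$e_1,\dots,e_i$ and $f_1,\dots,f_i$ span the same space $V_i$ for $i=j$ and for
$i=n-j$. By (a), $x_j>x_{j+1}$ and $y_j>y_{j+1}$. So $V_j$ and $V_{n-j}$ are
orthogonal complements for $B$. They are also orthogonal complements for $A$:
in the inner case for the same reason, and in the outer case because they are
$\sigma$-stable. Hence $tV_j=V_j$, which contradicts (P1).
\end{proof}

Conditions (a) and (b) give $0\le y_j-x_j\le n/2$ and $y_j-y_{j+1}\le n/2$. So
they define a compact set $\Pi$ of shapes, and only $(\log X)^{O(1)}$ pairs
$(\lambda^{(1)},\lambda^{(2)})$ occur. Write $r_+=\max(r,0)$. By
Lemma~\ref{det}, the number of $\gamma$ satisfying (\ref{ball}) is
$\ll(\log X)^{O(1)}X^{d+\sum_{i,j}(x_j-y_i)_+}$. By (\ref{mult}), the number of
special polynomials attached to a given pair is therefore
\begin{equation}\label{cusp}
\ll(\log X)^{O(1)}X^{d+\Phi(x,y)},
\end{equation}
where
$$\Phi(x,y)=\sum_{i,j}(x_j-y_i)_+-\sum_{i<j}(y_i+y_j)_+-
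\begin{cases}\sum_{i<j}(x_i+x_j+1)_+&\text{in the inner case,}\\[2pt]
\frac12\sum_{i<j}(x_i-x_j)&\text{in the outer case.}\end{cases}$$

\begin{lemma}\label{exponent}
On $\Pi$ we have $\Phi\le0$. If $\Phi(x,y)=0$, then one of the following holds.
\begin{enumerate}
\item All $x_j=-1/2$ and all $y_i=0$.
\item We are in the inner case, and $x_1+1/2=m$ or $y_1=m$.
\item We are in the outer case, $y_1=\dots=y_m=n/2$, and either $x_m=n/2$ or
$x_{m+1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Inner case.} Put $u_j=x_j+1/2$. Both $u$ and $y$ change sign when
reversed. So (a) says that $|u_j-y_j|\le1/2$, and (b) says that
$y_j-1/2\le u_{j+1}$ or $u_j-1/2\le y_{j+1}$. These conditions are symmetric in
$u$ and $y$. For fixed $i$ and $j\ge i$ put
$$a_j=u_i+y_j-\tfrac12,\quad b_j=y_i+u_j-\tfrac12,\quad p_j=u_i+u_j,\quad
q_j=y_i+y_j.$$
Note that $a_i=b_i$. Then $-\Phi=\sum_i\Psi_i$, where
$$\Psi_i=\sum_{j>i}\big((p_j)_++(q_j)_+-(a_j)_+-(b_j)_+\big)-(a_i)_+.$$
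We have $a_j,b_j\le\min(p_j,q_j)$ and $a_n,b_n\le0$. For $j<n$, either
$a_j\le p_{j+1}$ or $b_j\le q_{j+1}$.

At each level $j$ with $i\le j<n$, match one term with level $j+1$ according to
this alternative. If $j>i$, match the other term with whichever of $p_j,q_j$
was not used by level $j-1$. The matching is injective, and each term is at
most its partner. Hence $\Psi_i\ge0$.

Suppose that $\Phi=0$ and that (1) fails. By symmetry we may assume $u\ne0$.
Take $i=1$. Then $p_2>0$, so $p_2$ equals its partner, which is $a_1$, $a_2$ or
$b_2$. Each possibility gives $u_2\le y_1-1/2$. Since $u_2\ge0$, we get
$y\ne0$, and by symmetry $y_2\le u_1-1/2$. So $a_j,b_j\ge0$ for all $j<n$. Each
level $1<j<n$ then contributes $1$ to $\Psi_1$, and $p_n=q_n=0$. Thus
$\Psi_1=0$ means that
$$u_1+y_1=n-\tfrac32.$$
Put $r_j=u_j-y_j$ and $r=\max|r_j|\le1/2$. By (b),
$$(u_j+y_j)-(u_{j+1}+y_{j+1})\le1+|r_j+r_{j+1}|\le1+2r-|r_j-r_{j+1}|.$$
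As $r_{n+1-j}=-r_j$, we have $\sum_j|r_j-r_{j+1}|\ge4r-2|r_1|$. Summing over
$j$ gives $n-2\le2r(n-2)-2(r-|r_1|)$. So $|r_1|=r=1/2$, and
$\max(u_1,y_1)=m$.

\emph{Outer case.} For real $s$, let $a(s)$ be the number of $x_j>s$, let
$b(s)$ be the number of $y_i>s$, and put $h=b-a$. Then $h\ge0$ and
$\int h=n/2$. The three sums in $\Phi$ are, with their coefficients,
$$\int a(n-b),\qquad\frac12\int\big(b(n-b)-\min(b,n-b)\big),\qquad
\frac12\int a(n-a).$$
Therefore
$$2\Phi=\int\big(\min(b,n-b)-h(n-h)\big)\,ds.$$
We have $b(-s)=n-b(s)$ for almost all $s$. By (b), if $0<j<n$, then $h$ cannot
vanish both at a point where $b=j$ and at a point where $b=n-j$. So when
$0<b(s)<n$, the values of $h(n-h)$ at $s$ and $-s$ add up to at least $n-1$.
As $n$ is odd, $n-1\ge2\min(b,n-b)$. This proves that $\Phi\le0$.

If $\Phi=0$, then $b$ takes only the values $0,m,m+1,n$. So
$y_1=\dots=y_m=c$ for some $c\ge0$. Also $a\in\{0,n\}$ to the left of $-c$. If
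$c=0$, this gives (1). Let $c>0$. For almost all $s\in(0,c)$, one of $h(s)$ and
$h(-s)$ is zero. By (b), $h$ vanishes on the whole of $(0,c)$ or on the whole
of $(-c,0)$. In either case $a\ge1$ on $(-c,0)$, so $a=n$ to the left of $-c$.
On the other of the two intervals $h(n-h)=n-1$ and $h\le m$, so $h=1$. Thus
$c=\int h=n/2$, and (3) holds.
\end{proof}

The shapes in (2) and (3) come from the trivial classes $\varepsilon=1$ and
$\varepsilon=t$. Condition (S1) excludes them.

\begin{lemma}\label{extreme}
If $\eta>0$ is small enough and $X$ is large, no special polynomial has a shape
within $\eta$ of a shape in Lemma~\ref{exponent}{\rm(2)} or {\rm(3)}.
\end{lemma}

\begin{proof}
We will find $z\in E$ and $i\in\{0,1\}$ with $\varepsilon z^2=t^i$, such that
$z\in\Or_w[t]$ at all primes $w\notin S$ of norm greater than $X^{O(\eta)}$.
Such a $z$ is an $S$-unit of $E$. By (P3), $\Or_w[t]$ is the maximal order at
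the remaining primes outside $S\cup T$, if $\eta$ is small. So $z\in R^\times$,
contradicting (S1).

In the inner case let $f$ be $e_1$ or $f_1$, and let $i$ be $1$ or $0$
respectively, chosen so that $f$ has norm $\ll X^{-m+\eta}$ at $w_0$. Its norms
elsewhere are bounded, and are at most $1$ outside $S\cup T'$. At $w_0$ we have
$|P'(t_j)|\asymp X^{n-1}$ for all $j$. So $\beta=\varepsilon t^{-i}f^2$ has all
its values $\ll X^{2\eta}$ there.

By Lagrange interpolation, the coefficient of $t^j$ in $\beta$ is
$\ll X^{2\eta-j}$ at $w_0$. It is bounded at all other places, and integral
outside $S\cup T'$. By the product formula $\beta\in k$. Taking norms gives
$\beta^n=N_{E/k}(f)^2$, and $n$ is odd, so $\beta=c^2$ with $c\in k$. The
primes outside $S\cup T'$ that divide $c$ have norm $\ll X^\eta$. Take $z=f/c$.

In the outer case let $I$ be the span of $f_1,\dots,f_m$. It is isotropic for
$B$, and its orthogonal complement $I^\perp$ is spanned by
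$f_1,\dots,f_{m+1}$. If $x_m$ is close to $n/2$, then $I$ is spanned by
$e_1,\dots,e_m$, so it is $\sigma$-stable. It is then isotropic for $A$, that
is, $t^{-1}I\subseteq I^\perp$. If $x_{m+1}$ is close to $0$, then $I^\perp$ is
$\sigma$-stable. So $A(\sigma I,I^\perp)=0$, and
$tI=\sigma I\subseteq I^\perp$.

In both cases $\dim(I+tI)=m+1$, since $t$ has no proper non-zero invariant
subspace. Applying induction to $I\cap t^{-1}I$ shows that $I$ has a basis
$z,zt,\dots,zt^{m-1}$. The orthogonality relations say that
$\tau(\varepsilon z^2t^{j-i})=0$ for $0\le j\le n-2$, with $i=1$ in the first
case and $i=0$ in the second. Hence $\varepsilon z^2t^{-i}\in k$. As before
this scalar is a square, and we rescale $z$ so that $\varepsilon z^2=t^i$.

Write $f_h=zg_h(t)$ for $1\le h\le m$, with $g_h=\sum_{j<m}g_{hj}Z^j$. Then
$\varepsilon f_h^2=t^ig_h(t)^2$, and the polynomial $Z^ig_h^2$ has degree less
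than $n$. By Gauss's lemma the $g_{hj}$ are integral outside $S\cup T'$, and
they are bounded at the places of $S\cup T'$ not over $v_0$.

Over $v_0$ we interpolate at the first $n-1$ roots. At $w_0$ these have size
$X$, the values of $P'$ have size $X^{n-1}$, and $\|f_h\|_B\ll X^{-n/2+\eta}$.
At $\bar w_0$ the roots have size $X^{-1}$, the values of $P'$ have size $X$,
and $\|f_h\|_B\ll1$. Hence
$$|g_{hj}|_{w_0}\ll X^{\eta-(1+i)/2-j},\qquad
|g_{hj}|_{\bar w_0}\ll X^{(1+i)/2+j}.$$
So the primes outside $S\cup T'$ that divide $\det(g_{hj})\ne0$ have norm
$\ll X^{m\eta}$. At all other primes $w\notin S\cup T'$, Cramer's rule gives
$z\in\Or_w[t]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{few}]
Fix a small $\eta>0$. By compactness, $\Phi$ has a negative upper bound on the
part of $\Pi$ at distance at least $\eta/2$ from its zeros. By (\ref{cusp}) and
Lemmas \ref{shape}--\ref{extreme}, all but $o(X^d)$ special polynomials have a
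shape within $\eta$ of the shape in Lemma~\ref{exponent}(1). For these, the
entries of $\lambda^{(1)}$, $\lambda^{(2)}$ and their inverses are
$\ll X^{O(\eta)}$.

The matrices $\gamma$ lie in a fixed finite union of cosets $\gamma_0\Delta$,
where $\Delta=\SL_n(\Or)$. Let $\Delta_\Sigma$ be the principal congruence
subgroup of level $\prod_{\pp\in\Sigma}\pp\Or$. For a suitable fixed smooth
$\phi$ of compact support, the characteristic function of the $S$-part of
$\Omega\alpha\Omega$ is, as a function of $g'$, at most a constant times
$X^d\int\phi(g)\phi(g'^{-1}g\alpha)\,dg$. Apply Theorem~\ref{decay} to the
periodizations of the left translates of $\phi$ by $\lambda^{(1)}$ and
$\lambda^{(2)}$. Their Sobolev norms are $\ll X^{O(\eta)}$. So each coset of
$\Delta_\Sigma$ contains
\begin{equation}\label{body}
\ll X^d[\Delta:\Delta_\Sigma]^{-1}+O_\Sigma(X^{d-\kappa+O(\eta)})
\end{equation}
solutions of (\ref{ball}), where the first implied constant is independent of
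$\Sigma$. We take $\eta$ so small that the second term has a power saving.

It remains to count the cosets allowed by (S2). Let $\pp\in\Sigma$, and reduce
the matrices of $A$ and $B$ modulo the chosen prime of $k$ over $\pp$. Let
$\gamma$ run through a coset $\gamma_0\Delta$ that contains a matrix coming
from a special polynomial. For each value of $A$, the matrix $B$ is then
uniformly distributed among the symmetric matrices with $\det B=\det A$. In the
outer case this holds because $A$ and $B$ depend on the reductions of $\gamma$
at the two different primes over $\pp$. There are $\asymp q_\pp^{d+n-1}$ such
matrices $B$.

Suppose that $A^{-1}B$ has $n$ distinct eigenvalues $t_i$, all $2e$-th powers
in $\F_\pp$, and let $f$ be an eigenvector for $t_1$. If $\gamma$ comes from a
special polynomial, then $B(f,f)P'(t_1)$ is a square times $\varepsilon(t_1)$,
so it is a square by (S2).

On the other hand, for large $q_\pp$ there are $\gg q_\pp^{n-1}$ choices of
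such $t_i$ with product $1$. For each of them there are $\gg q_\pp^d$
decompositions into $A$-orthogonal lines for which $A(f,f)$ has a prescribed
square class on the first line. These data determine $B$, and each $B$ arises
at most $n!$ times. So (S2) excludes a proportion at least $1-\theta$ of the
residue classes, where $\theta<1$ depends only on $n$ and $e$. We add to $T'$
the finitely many primes for which $q_\pp$ is too small.

By strong approximation, at most $\theta^{|\Sigma|}[\Delta:\Delta_\Sigma]$
cosets of $\Delta_\Sigma$ in $\gamma_0\Delta$ are allowed. Multiply by
(\ref{body}), divide by the multiplicity in (\ref{mult}), and sum over
$\lambda^{(1)}$ and $\lambda^{(2)}$. Both sums converge, and the proposition
follows.
\end{proof}

\section{The congruence kernel of $\U(\Z G)$}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\G$ be an absolutely almost simple simply connected group of type
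$A_{n-1}$ over a number field $K$, with $n\ge3$ odd. Let $S$ be a finite set of
places containing the archimedean ones. Assume that $\G$ is isotropic at the
finite places of $S$ and splits at some place of $S$. If $\G$ is an outer form,
assume {\rm(MP)}. Then the $S$-congruence kernel of $\G$ is central and is
isomorphic to a subgroup of $\mu(K)$.
\end{theorem}

\begin{proof}
Suppose that $C$ is not central, and keep the notation of Sections 3 to 5. Let
$t\in\Gamma\cap W$ have a characteristic polynomial satisfying (P1)--(P3), and
identify $E$ with $k(t)\subseteq D$. Then $R^1\subseteq\G(K)$.

An element $\varepsilon\in R^1$ lies in $U_\pp$ for $\pp\notin S\cup T$. For
$\pp\in T$ it lies in the maximal compact subgroup of the centralizer of $t$,
and $U_\pp$ meets this subgroup with an index that does not depend on $t$. Also
$\Gamma$ is normal of index $e_0$ in $\G(K)\cap U$. So there is a multiple $e$
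of $n$, independent of $t$ and $X$, such that $\varepsilon^{e/n}\in\Gamma$ for
all $\varepsilon\in R^1$.

The centralizer of $t$ is anisotropic over $K$ and split over $K_{v_0}$. By the
unit theorem for tori, $R^1$ has rank at least $n-1\ge2$. Suppose that
$z\in R^\times$ and $z^2\in R^1$. After a change of sign $N_{E/k}(z)=1$. In the
outer case $z\bar z=\pm1$, and the sign is $+$ because $n$ is odd and
$N_{E/k}(z\bar z)=1$. Thus an element of $R^1$ that is a square in $R^\times$
is a square in $R^1$. Since $R^1$ has at least four square classes, some
$\varepsilon\in R^1$ satisfies (S1).

By Proposition~\ref{null}, choose a finite set $\Sigma$ of primes outside
$S\cup T'$, split completely in $k(\zeta_{2e})$, such that
$\mathcal N=\bigcup_{\pp\in\Sigma}\mathcal N_\pp$ is a null set and
$c_2\theta^{|\Sigma|}<c_1$. Assume that $t\notin\mathcal N$. Let
$\pp\in\Sigma$, and suppose that the roots $t_i$ of $P$ modulo $\pp$ are
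distinct $2e$-th powers in $\F_\pp$.

The element $\varepsilon^{e/n}\in\Gamma$ commutes with $t$, and
$t\notin\mathcal N_\pp$. So $\varepsilon^e$ is a power of $t$ modulo $\pp$.
Hence each $\varepsilon(t_i)$ is a square times an $e$-th root of unity. It is
a square, because $\F_\pp$ contains the $2e$-th roots of unity. Therefore $P$
is $\Sigma$-special.

For large $X$, Proposition~\ref{many} now gives at least $c_1X^d$ special
polynomials, contradicting Proposition~\ref{few}. So $C$ is central, and
Theorem~\ref{known}(2) completes the proof.
\end{proof}

An algebra of odd degree splits at every archimedean place. So we obtain the
following, with no further hypothesis.

\begin{corollary}\label{division}
Let $D$ be a central simple algebra of odd degree at least $3$ over a number
field $K$. Let $S$ be a finite set of places containing the archimedean ones
and no finite place at which $D$ is a division algebra. The $S$-congruence
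kernel of $\SL_1(D)$ is isomorphic to $\mu(K)$ if all places of $S$ are
complex. Otherwise every $S$-arithmetic subgroup is a congruence subgroup.
\end{corollary}

By Margulis's arithmeticity theorem \cite{Mar}, a lattice in $\SL_n$ over a
local field of characteristic zero, $n\ge3$, comes from a pair $(\G,S)$
satisfying (H). Using \cite{OAI} for (MP) in the outer case, we deduce the next
statement.

\begin{corollary}
Let $n\ge3$ be odd. Every lattice in $\SL_n$ over a local field of
characteristic zero has finite congruence kernel. The kernel is trivial if the
field is real or non-archimedean.
\end{corollary}

We return to group rings. The congruence kernel of $\U(\Z G)$ is the kernel of
the map from its profinite completion to its completion with respect to the
reductions modulo positive integers. As in \cite{JOR}, a simple component of
$\Q G$ is \emph{exceptional} if it is of one of two kinds. The first consists
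of the non-commutative division algebras that are not totally definite
quaternion algebras. The second consists of the algebras $M_2(D)$, with $D$
equal to $\Q$, an imaginary quadratic field or a non-commutative division
algebra.

\begin{theorem}
Let $G$ be a finite group all of whose exceptional components have odd degree.
Then the congruence kernel of $\U(\Z G)$ is finite. If $G$ has odd order, this
kernel is isomorphic to
$$\prod_\chi\mu(\Q(\chi)),$$
where $\chi$ runs through the non-linear irreducible characters of $G$ up to
Galois conjugacy.
\end{theorem}

\begin{proof}
Let $A_1,\dots,A_r$ be the simple components of $\Q G$. By Chevalley's theorem
\cite{Che}, every subgroup of finite index in the group of central units is a
congruence subgroup. Hence a unit of sufficiently deep level is the product of
a central unit and a unit of reduced norm one, both of any prescribed level. It
follows that the congruence kernel of $\U(\Z G)$ is the product of those of the
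groups $\SL_1(A_i)$.

If $A_i$ is not exceptional, then either the arithmetic subgroups of
$\SL_1(A_i)$ are finite, or $\SL_1(A_i)$ is isotropic of real rank at least
two. Its congruence kernel is finite by \cite{Rag}. The remaining components
are covered by Corollary~\ref{division}.

If $|G|$ is odd, then every non-linear irreducible character $\chi$ has odd
degree and is not real-valued. So the corresponding component has odd degree,
and its centre $\Q(\chi)$ is totally complex. Apply Corollary~\ref{division}
again.
\end{proof}

\begin{example}\rm
Let $G=C_7\rtimes C_9$, with $C_9$ acting through its quotient of order $3$.
The non-commutative components of $\Q G$ are $M_3(\Q(\sqrt{-7}))$ and a
division algebra of degree $3$ over $\Q(\zeta_3,\sqrt{-7})$. The congruence
kernel of $\U(\Z G)$ is therefore $C_2\times C_6$. In particular, every
subgroup of finite index has index at most $12$ in the smallest congruence
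subgroup containing it.
\end{example}

\begin{remark}\rm
The parity of $n$ is used to take square roots of scalars, to define $\sigma$,
and in the outer case of Lemma~\ref{exponent}. For $n=2$ the cusp is not
negligible in (\ref{cusp}), so the method does not reach the exceptional
quaternion components of nilpotent groups. It also leaves aside the outer forms
that split at no place of $S$. For odd $n$, these occur only when $K$ is
totally real and $k$ is totally imaginary.
\end{remark}

\end{document}
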